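\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,natbib}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{condition}{Condition}
\renewcommand\thecondition{C\arabic{condition}}
\def\E{\mathrm{E}}
\def\eps{\varepsilon}

\begin{document}

\title{\bf Stochastic Planning at the Cost of Deterministic Search}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper studies how many calls to a simulator are needed to estimate the optimal value of a Markov decision process with $A$ actions, horizon $H$ and an unrestricted state space. Kearns, Mansour and Ng showed that $(AH/\eps)^{O(H)}$ calls suffice for accuracy $\eps$ and that order $A^H$ calls are necessary, and left the gap open. We prove that their lower bound has the correct growth rate. For every $\delta>0$ there is a constant $p$ such that $A^{(1+\delta)H}\eps^{-p}$ calls suffice. The estimator is built from averages of statistics computed on independent blocks of simulations. For a discount factor $\gamma$, it follows that the optimal exponent of $1/\eps$ is asymptotic to $\log A/\log(1/\gamma)$ whenever this ratio diverges. It also follows that a language with a public-coin interactive proof using $c$ prover bits can be decided in randomized time $2^{(1+\delta)c}$ times a polynomial, whatever the number of rounds.
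\end{abstract}

\noindent{\it Keywords:} Distributed statistics, generative model, Markov decision process, multilevel Monte Carlo, sparse sampling

\section{Introduction}

Many sequential decision problems have state spaces too large to enumerate and are specified only by a simulator. A decision at the current state must then be based on simulated futures, at a cost that does not depend on the number of states. When the transitions are deterministic, one can try all $A^H$ sequences of $H$ actions. When they are random, later actions may respond to earlier outcomes, and the optimal value is a nest of $H$ expectations and $H$ maxima. The question is how much more this nest costs than exhaustive search.

The question goes back to \citet{KMN}. Their sparse sampling algorithm uses $(AH/\eps)^{O(H)}$ calls, and their lower bound is the cost $A^H$ of the deterministic case. Two lines of later work bear on the gap. The first uses additional structure. \citet{BM} restricted the planner to fixed action sequences. \citet{Grill16} and \citet{Jonsson} gave bounds depending on the number of successor states or on the gaps between actions. \citet{Grill19} treated entropy-regularized values, and noted that no polynomial dependence on $1/\eps$ was then known without regularization.

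The second line uses multilevel Monte Carlo \citep{Heinrich,Giles}. \citet{Beck} obtained a cost polynomial in $1/\eps$ for discounted problems, with an exponent that was not shown to be optimal. For nested expectations of fixed depth, \citet{SW} and \citet{Sen} obtained nearly the rate $\eps^{-2}$. The bounds for these recursions lose a further factor at each level of nesting. Even a constant factor per level raises the base of the exponential in $H$, and we know of no earlier bound whose base comes arbitrarily close to $A$.

In this paper, we show that random transitions do not raise the base. If $N(H,\eps)$ is the smallest number of calls giving accuracy $\eps\le1/3$, then for every $\delta>0$,
\[
A^H/2\ \le\ N(H,\eps)\ \le\ A^{(1+\delta)H}\eps^{-p(\delta)}.
\]
Our estimator uses averages of the same form as the distributed statistic studied by \citet{CP}. That statistic averages a costly nonlinear statistic over many small blocks, which lowers the variance and leaves the bias of a single block. We use block averages in two ways. First, we combine blocks of different sizes to obtain a finite growth rate and to pass from moderate to high accuracy. Second, since averaging removes variance at polynomial cost, a block statistic can be designed with regard to its mean alone. We construct a noisy but cheap block statistic whose mean never exceeds the optimal value. With it, any algorithm whose growth rate exceeds $\log A$ can be turned into one with a strictly smaller rate. This self-improvement is the main new step.

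Section 2 sets out the problem and the lower bound. Section 3 treats the distributed statistics, and Section 4 gives the self-improvement. The main theorem and its discounted form are in Section 5. Section 6 applies them to interactive proofs, and Section 7 lists what remains open. All proofs are in the supplementary material.

\section{Planning with a simulator}

We index states by their \emph{height}, the number of decisions still to be made.

\begin{condition}\label{C1}
There are $A\ge2$ actions, measurable state spaces $S_H,\ldots,S_0$ and an initial state $s_*\in S_H$. Taking action $a$ at $s\in S_h$, $h\ge1$, leads to a state $s'\in S_{h-1}$ drawn from a Markov kernel $P(\cdot\mid s,a)$. The payoff is a measurable function $f:S_0\to[0,1]$.
\end{condition}

Write $\E_{s,a}$ for expectation over $s'\sim P(\cdot\mid s,a)$. The optimal values are given by $V=f$ on $S_0$ and
\begin{equation}\label{bell}
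Q(s,a)=\E_{s,a}V(s'),\qquad V(s)=\max_aQ(s,a).
\end{equation}

\begin{condition}\label{C2}
An algorithm is given $s_*$. In one call, it names an action $a$ and a state $s$ of positive height that it already holds, and receives an independent draw from $P(\cdot\mid s,a)$. It may be adaptive and randomized. It can store states, but observes only the payoffs of the terminal states it receives.
\end{condition}

The last restriction strengthens the upper bounds, and the lower bound does not use it. Conditions \ref{C1} and \ref{C2} are assumed throughout. Let $N(H,\eps)$ be the least $N$ such that some algorithm with at most $N$ calls estimates $V(s_*)$ with root mean square (RMS) error at most $\eps$ in every model. The dependence on $A$ is suppressed.

Three elementary reductions will be used repeatedly.
\begin{enumerate}
\item Steps in which nothing happens can be added, so $N(H,\eps)$ is nondecreasing in $H$.
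\item Estimating $Q(s,a)$ is a problem of the same kind, in which every action at $s$ has the effect of $a$.
\item Bounded random payoffs, and bounded random rewards collected along the path, are covered by appending their running total to the state and rescaling. By backward induction, the optimal value depends on them only through their means.
\end{enumerate}
Also, a uniform change of at most $c$ in the mean payoff changes every value by at most $c$.

The following bound of \citet{KMN} is the benchmark.

\begin{proposition}\label{low}
If $\eps\le1/3$, then $N(H,\eps)\ge A^H/2$, even for deterministic models.
\end{proposition}

\section{Distributed statistics}

Suppose that at all states of some height we have randomized estimators $\hat V_l(s')$, $l\ge0$, such that
\begin{equation}\label{acc}
\hat V_0=0,\qquad \|\hat V_l(s')-V(s')\|_q\le\sigma2^{-l},
\end{equation}
where $\|\cdot\|_q$ is the $L^q$ norm and $q\ge2$. Put $U_l(s')=\E\hat V_l(s')$.

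Let $s$ be one step higher and let $a$ be an action. A \emph{block of level $l$} consists of a draw $s'\sim P(\cdot\mid s,a)$ and the simulations used by one run each of $\hat V_l(s')$ and $\hat V_{l-1}(s')$. We take $K_l=8^{i-l}$ independent blocks of each level $l\le i$ and form
\begin{equation}\label{dist}
\hat Q_i(s,a)=\sum_{l=1}^{i}K_l^{-1}\sum_{k=1}^{K_l}\big\{\hat V_l(s'_{lk})-\hat V_{l-1}(s'_{lk})\big\},\qquad \hat Q_0=0.
\end{equation}
Each inner average is a distributed statistic. The telescoping sum over levels is the multilevel device of \citet{Heinrich} and \citet{Giles}.

\begin{theorem}\label{thm:dist}
Under \eqref{acc},
\[
\E\hat Q_i(s,a)=\E_{s,a}U_i(s')\qquad\text{and}\qquad
\|\hat Q_i(s,a)-Q(s,a)\|_q\le10(q-1)^{1/2}\sigma2^{-i}.
\]
\end{theorem}

Thus the bias is that of the largest block, which is simulated only once. Maximizing \eqref{dist} over $a$ at every height gives a first bound. It adapts the recursions of \citet{SW} and \citet{Sen}, with the dependence on $A$ and $H$ made explicit.

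\begin{proposition}\label{base}
Let $q=\max(2,\log A)$. For $0<\eps\le1$,
\[
N(H,\eps)\le16\,(4\times10^6Aq^2)^H\eps^{-4}.
\]
\end{proposition}

This is enough for our purpose when $A$ is very large, but for fixed $A$ it loses a constant at every step. The next result allows such constants to be paid only once every $j$ steps.

\begin{theorem}\label{lift}
For an integer $j\ge1$, let $N_0\ge N(j,10^{-5}j^{-4})$ and $W=10N_0+150j^2$. Then, for all $H\ge1$ and $0<\eps\le1$,
\[
N(H,\eps)\le W^{1+(1+2/j)\lceil H/j\rceil}\,\eps^{-\log_2W}.
\]
\end{theorem}

The proof subtracts a coarse estimate of the value and solves the remaining problem to moderate relative accuracy. This is reward shaping \citep{NHR}, used in the spirit of the variance reduction of \citet{Sidford}. The exact formula for the mean in Theorem \ref{thm:dist} makes the subtracted terms cancel. By Theorem \ref{lift}, it remains to find the growth rate at accuracies polynomially small in the horizon.

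\section{Sequentially weighted block statistics}\label{sec:self}

Fix $A$. We call $\lambda$ \emph{attainable} if
\[
\limsup_{H\to\infty}H^{-1}\log N(H,H^{-\nu})\le\lambda\qquad\text{for every }\nu>0.
\]
Given an attainable $\lambda>\log A$, define constants $\mu,\tau,\ell,\Lambda$ by
\begin{equation}\label{const}
\mu=\lambda-\log A,\quad 1-e^{-\tau}=e^{-\mu/2},\quad
\ell=1+16\tau\mu^{-1}\log A,\quad \Lambda=e^\ell-1.
\end{equation}

\begin{theorem}\label{self}
If $\lambda>\log A$ is attainable, then so is $\lambda-\mu/(64\Lambda)$.
\end{theorem}

We cut the horizon into segments of $j$ steps. At the bottom of a segment we keep lower bounds on $V$ of many \emph{grades}, where grade $i$ has a cost proportional to $e^{-\tau i}$. The given algorithm carries such a bound to the top of the segment with about $e^{\lambda j}$ evaluations. The statistic constructed below needs the equivalent of only $e^{(\lambda-\mu/2)j}$ evaluations, so it can afford a better grade. It recovers only a small fraction of the difference between the two grades. However, this fraction does not shrink with $j$, and the gains accumulate over the segments.

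\subsection{Graded lower bounds}

Fix $\nu>0$ and put
\begin{equation}\label{par}
\begin{gathered}
\eps=H^{-\nu},\qquad j=\lceil H^{1/2}\rceil,\qquad n=\lceil H/j\rceil,\qquad
\Delta=\lfloor\mu j/(2\tau)\rfloor,\qquad \zeta=\eps^2H^{-2},\\
\theta=\frac{32\Lambda\log(2/\eps)}{n\Delta},\qquad
\alpha_m=\exp\Big(-\frac{m\theta\Delta}{16\Lambda}\Big),\qquad
R=2+(2/\eps)^{32\Lambda}.
\end{gathered}
\end{equation}
Here $H$ is large, and we extend the horizon to $nj$. For $m=0,\ldots,n$, we define block statistics $X_{m,i}(u)$, $0\le i\le m\Delta$, at the states $u$ of height $mj$. The first is $X_{0,0}=f$. They determine the nonrandom functions
\begin{equation}\label{L}
L_{m,i}(u)=\max\Big\{0,\ \max_{i\le r\le m\Delta}\E X_{m,r}(u)\Big\},
\end{equation}
with $L_{m,i}=0$ for $i>m\Delta$. We will prove that $|X_{m,i}|\le R$ and $L_{m,i}\le V$.

Suppose that the statistics at height $mj$ have been defined, and write $L_i=L_{m,i}$. In what follows, every use of an estimator is a fresh independent run.

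\medskip
\noindent\textbf{Step 1.} Replace each mean in \eqref{L} by the average over $K=\lceil(n\Delta+1)R^2/\zeta^2\rceil$ independent blocks, and clip the result to $[0,1]$. Call this $\hat L_i(u)$. Its squared error is at most the sum of the squared errors of the averages, so its RMS error is at most $\zeta$.

\medskip
\noindent\textbf{Step 2.} At heights $mj+h$, $0\le h\le j$, let $V_i$ and $Q_i$ be the solutions of \eqref{bell} that start from $V_i=L_i$ at height $mj$. Define the gaps
\[
g_i(s,a)=V_i(s)-Q_i(s,a)\ge0.
\]
For $h\ge1$, run an algorithm achieving $N(h,\zeta)$ with the random payoff $\hat L_i$, and clip its output to $[0,1]$. This gives estimators $\tilde V_i(s)$ and $\tilde Q_i(s,a)$ with RMS errors at most $2\zeta$. Hence $\tilde g_i=\max(\tilde V_i-\tilde Q_i,0)$ satisfies
\begin{equation}\label{gerr}
\E|\tilde g_i(s,a)-g_i(s,a)|\le4\zeta.
\end{equation}
For $i>m\Delta$, all quantities in Steps 1 and 2 are zero and require no calls.

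\subsection{Weighting the actions}

Let $I=(m+1)\Delta$, $b_i=\alpha_me^{\theta i}/\Lambda$ and $(i-\Delta)_+=\max(i-\Delta,0)$. We define $Y_i(s)$, $1\le i\le I$, upward through the segment.

\medskip
\noindent\textbf{Step 3.} At a state $u$ of height $mj$, let $Y_i(u)-1$ be
$\{\hat L_{(i-\Delta)_+}(u)-\hat L_i(u)\}/b_i$ clipped to $[0,\Lambda]$.

\medskip
\noindent\textbf{Step 4.} At a higher state $s$, do the following independently for each action $a$ and each $r=i,\ldots,I$. Draw one successor $s'\sim P(\cdot\mid s,a)$, generate $Y_r(s')$ and $x=\tilde g_r(s,a)/b_r$, and set
\[
Z_{a,r}=\begin{cases}(1-x)Y_r(s'),&x\le1/2,\\ 1,&x>1/2.\end{cases}
\]
Then put
\begin{equation}\label{Y}
Y_i(s)=\frac{\sum_a\prod_{r=i}^IZ_{a,r}}{\sum_a\prod_{r=i+1}^IZ_{a,r}},
\end{equation}
where an empty product equals $1$.

\medskip
\noindent\textbf{Step 5.} At height $(m+1)j$, set $X_{m+1,0}=\tilde V_0-6j\zeta$ and
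\begin{equation}\label{X}
X_{m+1,i}=\tilde V_i+\frac{b_i}{2\ell}(Y_i-1)-6j\zeta,\qquad 1\le i\le I.
\end{equation}

After $n$ segments, the estimator of $V(s_*)$ is the statistic of Step 1 with $m=n$ and grade $i_*=\lfloor n\Delta/(32\Lambda)\rfloor$.

Formula \eqref{Y} is a weighted average of the $Z_{a,i}$. Its weights come from cheaper, independent blocks, so the choice of action creates no upward bias. The weights are those of the Bayes mixture for sequential prediction \citep{Dawid,Vovk}, which loses at most $\log A$ in total logarithmic score against the best action. Related ideas are the multiplicative policy update of \citet{DH} and the use of one experts algorithm per state by \citet{EKM}. Here the rounds of prediction are the grades. Their costs form a geometric series, so all rounds together cost only $e^{\mu/2}$ times the budget of the last.

\section{Asymptotic cost of planning}

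By Proposition \ref{base}, the smallest attainable rate is finite. By Theorem \ref{self}, it cannot exceed $\log A$. Theorem \ref{lift} then gives the main result.

\begin{theorem}\label{main}
For every $\delta>0$ there is a finite $p=p(\delta)$ such that, for all $A\ge2$, $H\ge1$ and $0<\eps\le1/3$,
\[
A^H/2\le N(H,\eps)\le A^{(1+\delta)H}\eps^{-p}.
\]
In particular, $N(H,\eps)=A^{\{1+o(1)\}H}$ if $H\to\infty$ and $\log(1/\eps)=o(H)$.
\end{theorem}

Table \ref{tab} compares the bounds.

\begin{table}[h]
\centering
\caption{Worst-case number of calls, and its growth per step for fixed $A$ and $\eps$. Here $C$ is an absolute constant.}\label{tab}
\begin{tabular}{|l|c|c|}
\hline
Method & Calls & Growth per step\\\hline
Sparse sampling & $(AH/\eps)^{O(H)}$ & unbounded\\
Multilevel recursion (Proposition \ref{base}) & $(CA\log^2A)^H\eps^{-4}$ & $CA\log^2A$\\
Theorem \ref{main} & $A^{(1+\delta)H}\eps^{-p}$ & $A^{1+\delta}$\\
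Lower bound & $A^H/2$ & $A$\\\hline
\end{tabular}
\end{table}

Now consider an infinite horizon with discount factor $\gamma\in(0,1)$, where each call returns a successor and a reward in $[0,1]$. Let $N_\gamma(\eps)$ be the least number of calls that gives RMS error $\eps$ for the optimal value in every such model.

\begin{corollary}\label{disc}
Let $\kappa=\log A/\log(1/\gamma)$. For every $\delta>0$,
\[
\kappa\le\liminf_{\eps\to0}\frac{\log N_\gamma(\eps)}{\log(1/\eps)}
\le\limsup_{\eps\to0}\frac{\log N_\gamma(\eps)}{\log(1/\eps)}\le(1+\delta)\kappa+p(\delta).
\]
Hence both limits are $\{1+o(1)\}\kappa$ as $\kappa\to\infty$, in particular as $\gamma\to1$.
\end{corollary}

The same exponents suffice for choosing actions. Estimate each $Q(s,a)$ with RMS error $\eta/(2A^{1/2})$ and take the action with the largest estimate. The expected gap $V(s)-Q(s,a)$ is then at most $\eta$. The loss of a policy is the expected sum of its gaps, discounted where appropriate. Repeating the choice at every step with $\eta=\eps/H$, or $\eta=\eps(1-\gamma)$, therefore gives an $\eps$-optimal policy.

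\section{Application to interactive proofs}

In a public-coin interactive proof, a polynomial-time verifier sends random bits, a prover replies, and the verifier finally evaluates the transcript. As usual, the transcript determines whose turn it is. The best acceptance probability is at least $2/3$ on inputs in the language and at most $1/3$ on other inputs.

Suppose that the prover sends at most $c$ bits in total. \citet{GH} showed that the language can be decided in randomized time $2^{O(c\log c)}$ times a polynomial. For $r$ rounds, the exponent can be refined to $O(c+r\log r)$ \citep{CY}. The prover faces a planning problem with two actions, so our bound removes the dependence on the rounds.

\begin{corollary}\label{ip}
Suppose that a language has a public-coin interactive proof in which the prover sends at most $c(n)$ bits on inputs of length $n$, where $c(n)$ is computable in time polynomial in $n$. Then, for every $\delta>0$, the language is decidable with bounded error in randomized time $2^{(1+\delta)c(n)}n^{O(1)}$. In particular, it is in $\mathrm{BPP}$ if $c(n)=O(\log n)$.
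\end{corollary}

A coefficient below $1$ in the exponent would improve exponentially on exhaustive search for satisfiability, since the prover can send an assignment.

\section{Conclusion}

We have shown that planning with a simulator has the same exponential growth in the horizon as deterministic exhaustive search. The lower bound of \citet{KMN} therefore has the asymptotically correct exponent, in both the finite-horizon and the discounted problem.

The result concerns exponents. The constant $p(\delta)$ given by the proof is very large, and the estimator is not proposed for practical use. We have not determined the exact exponent for a fixed discount factor, or whether $A^H$ times a polynomial in $H/\eps$ suffices. The argument also uses the fact that any choice of action gives a lower bound on the value. It does not cover games with a minimizing opponent.

\newpage
\appendix
\section*{\centering Supplementary material}

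\section{Proofs}

We first record two known facts. The first is the moment inequality of \citet{Rio}, stated for independent variables. For $q=2$ it is the additivity of variance.

\begin{lemma}\label{rio}
If $q\ge2$ and $\xi_1,\ldots,\xi_K$ are independent, centered and in $L^q$, then
$\|\sum_k\xi_k\|_q^2\le(q-1)\sum_k\|\xi_k\|_q^2$.
\end{lemma}

The second underlies reward shaping and the performance difference formula of \citet{KL}. It follows from the tower property and telescoping.

\begin{lemma}\label{tel}
Let $s_0,a_0,\ldots,s_t$ be a path from a fixed $s_0$ under any policy, and let $U$ be bounded and measurable. Then
\[
\E\sum_{d=0}^{t-1}\{\E_{s_d,a_d}U(s')-U(s_d)\}=\E U(s_t)-U(s_0).
\]
\end{lemma}

\subsection{Proof of Proposition \ref{low}}

\begin{proof}
Take the deterministic $A$-ary tree of depth $H$ with $f=0$. If an algorithm makes at most $A^H/2$ calls, some leaf is reached with probability at most $1/2$. Change the payoff of that leaf to $1$, so that $V(s_*)=1$. With the same internal randomness, the outputs in the two models agree with probability at least $1/2$. Since $z^2+(1-z)^2\ge1/2$, the two mean square errors sum to at least $1/4$. One of them exceeds $1/9$.
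\end{proof}

\subsection{Proof of Theorem \ref{thm:dist}}

\begin{proof}
The means in \eqref{dist} telescope to $\E_{s,a}U_i(s')$, which is within $\sigma2^{-i}$ of $Q(s,a)$. A summand of level $l$ has norm at most $3\sigma2^{-l}$, and at most $6\sigma2^{-l}$ after centering. By Lemma \ref{rio},
\[
\|\hat Q_i-\E\hat Q_i\|_q^2\le36(q-1)\sigma^2\sum_{l=1}^i4^{-l}8^{l-i}\le72(q-1)\sigma^24^{-i}.
\]
The claim follows because $1+72^{1/2}<10$.
\end{proof}

\subsection{Proof of Proposition \ref{base}}

\begin{proof}
Put $\hat V_0=0$ everywhere. For $i\ge1$, put $\hat V_i=f$ at height $0$ and $\hat V_i(s)=\max_a\hat Q_i(s,a)$ above it. The $L^q$ norm of the largest of $A$ absolute errors is at most $A^{1/q}\le e$ times the largest of their norms. By Theorem \ref{thm:dist} and induction, \eqref{acc} holds at height $h$ with $\sigma=(28q^{1/2})^h$.

The number of calls at height $h$ is at most $(6A)^h16^i$. This follows by induction from
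\[
A\sum_{l=1}^i8^{i-l}\{1+2(6A)^{h-1}16^l\}\le(6A)^h16^i.
\]
Take $i=\lceil\log_2\{(28q^{1/2})^H/\eps\}\rceil$ and use $6\times28^4<4\times10^6$.
\end{proof}

\subsection{Proof of Theorem \ref{lift}}

\begin{proof}
We construct estimators $\hat V_i$ that satisfy \eqref{acc} at height $h$ with $q=2$ and $\sigma=\sigma_h=(1+1/j)^{\lceil h/j\rceil}$. Their cost will be at most $W^{\lceil h/j\rceil+i}$. In this proof, the cost counts the simulator calls and also the invocations of the estimators $\hat V_l$.

Put $\hat V_0=0$, and $\hat V_i=f$ at height $0$ for $i\ge1$. We proceed by induction on $h+i$. Let $s_0$ have height $h\ge1$, let $i\ge1$, and write $t=\min(j,h)$ and $\eta=\sigma_h2^{-i}$.

Consider the problem of horizon $t$ from $s_0$ with the original transitions and the random rewards
\[
\rho_d=\hat Q_{i-1}(s_d,a_d)-\hat V_{i-1}(s_d)\quad(0\le d<t),\qquad
\rho_t=\hat V_i(s_t)-\hat V_{i-1}(s_t).
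\]
Each reward is generated by fresh runs, with $\hat Q_{i-1}$ as in \eqref{dist}. By Theorem \ref{thm:dist} and Lemma \ref{tel}, the expected total reward of any policy is $\E U_i(s_t)-U_{i-1}(s_0)$. Also, $V(s_0)$ is the maximum of $\E V(s_t)$ over policies. The optimal value $v$ of the new problem therefore satisfies
\begin{equation}\label{shape}
|v+U_{i-1}(s_0)-V(s_0)|\le\sigma_{h-t}2^{-i}=\frac{\eta}{1+1/j}\le\eta-\frac{\eta}{2j}.
\end{equation}

We estimate $v+U_{i-1}(s_0)$ with three sources of error.
\begin{enumerate}
\item Clip each reward to $[-B\eta,B\eta]$, where $B=1500j^2$. By Theorem \ref{thm:dist}, each reward has $L^2$ norm at most $22\eta$ given the state and action. Since $(|z|-c)_+\le z^2/(4c)$, clipping changes its mean by at most $121\eta/B$. There are at most $2j$ rewards, so $v$ changes by at most $\eta/(6j)$.
\item The clipped total lies in an interval of length $4jB\eta$. After rescaling, $N_0$ calls to the new problem estimate its value with RMS error at most $4jB\eta\cdot10^{-5}j^{-4}\le\eta/(6j)$.
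\item The average of $144j^2$ independent runs of $\hat V_{i-1}(s_0)$ estimates $U_{i-1}(s_0)$ with RMS error at most $2\eta/(12j)=\eta/(6j)$.
\end{enumerate}
Let $\hat V_i(s_0)$ be the sum of the last two estimates. By \eqref{shape}, its RMS error is at most $\eta$, as required.

For the cost, put $J=W^{\lceil h/j\rceil+i-1}$. Each run of $\hat V_{i-1}$ costs at most $J$. So does each run of $\hat V_i(s_t)$, because $\lceil(h-t)/j\rceil=\lceil h/j\rceil-1$. Since $W\ge16$, a run of $\hat Q_{i-1}$ costs at most $3J\sum_{r\ge0}(8/W)^r\le6J$. One call to the new problem thus costs at most $10J$. The total is at most $1+(10N_0+144j^2)J\le WJ$, which completes the induction.

Finally, take $h=H$ and $i=\lceil\log_2(\sigma_H/\eps)\rceil\le1+(2/j)\lceil H/j\rceil+\log_2(1/\eps)$.
\end{proof}

\subsection{Proof of Theorem \ref{self}}

\begin{proof}
We use the notation of Section \ref{sec:self}. Limits are taken as $H\to\infty$ with $A,\lambda,\nu$ fixed. Note that $\alpha_n=\eps^2/4$ and $R=2+e^{\theta n\Delta}$. For large $H$,
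\begin{equation}\label{large}
\Delta\ge\frac{\mu j}{4\tau},\qquad \theta\Delta\le1,\qquad
17nj\zeta\le\frac{\alpha_n}{16\Lambda},\qquad i_*\ge1.
\end{equation}

Let $\Gamma_0\ge1$ be the least number such that $N(h,\zeta)\le\Gamma_0e^{\lambda h}$ for $1\le h\le j$. We claim that $\Gamma_0=e^{o(j)}$. If $h\ge j^{1/2}$, then $\zeta\ge h^{-8\nu-8}$, so attainability gives $\log N(h,\zeta)\le\{\lambda+o(1)\}h$ uniformly. For smaller $h$, use $N(h,\zeta)\le N(\lceil j^{1/2}\rceil,\zeta)=e^{o(j)}$. This proves the claim.

Put
\[
F=K(n\Delta+1),\qquad \Gamma=9j\Gamma_0Fe^\lambda,\qquad G_m=(\Gamma e^{\lambda j})^m.
\]
Since $F$ is bounded by a power of $H$, we have $\Gamma=e^{o(j)}$.

Let $y_{m,i}=V-L_{m,i}$. We prove by induction on $m$ that the following hold at every state of height $mj$.
\begin{itemize}
\item[(a)] $\E X_{m,i}\le V$ and $|X_{m,i}|\le R$ for $0\le i\le m\Delta$.
\item[(b)] $y_{m,0}\le8mj\zeta$.
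\item[(c)] $\theta\sum_{i\ge1}e^{-\theta i}y_{m,i}\le\alpha_m$.
\item[(d)] A run of $X_{m,i}$ uses at most $G_me^{-\tau i}$ calls.
\end{itemize}
They hold for $m=0$, because $\theta/(e^\theta-1)\le1$.

Assume them for some $m<n$, and write $y_i=y_{m,i}$. By (a) and \eqref{L}, $y_i$ is nonnegative and nondecreasing in $i$. In particular, $V_i\le V$ and $Q_i\le Q$ throughout the segment. For $i\ge1$, (c) gives
\begin{equation}\label{sup}
\alpha_m\ge\theta y_i\sum_{r\ge i}e^{-\theta r}\ge e^{-\theta i}y_i.
\end{equation}
Hence the differences
\[
w_i=L_{(i-\Delta)_+}-L_i=y_i-y_{(i-\Delta)_+}
\]
satisfy $0\le w_i\le y_i\le\Lambda b_i$, and $w_i=0$ for $i>I$. The clipping in Step 3 therefore does not increase the error, and at height $mj$,
\begin{equation}\label{leaf}
\E|Y_i(u)-1-w_i(u)/b_i|\le2\zeta/b_i.
\end{equation}
Since \eqref{Y} is a weighted average of the $Z_{a,i}$, we also have $2^{-j}\le Y_i\le1+\Lambda=e^\ell$ throughout the segment.

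\medskip
\noindent\emph{Proof of (a).} We show that at height $mj+h$,
\begin{equation}\label{sound}
\E Y_i(s)\le1+\{V(s)-V_i(s)+4(h+1)\zeta\}/b_i.
\end{equation}
For $h=0$, this follows from \eqref{leaf} and $w_i\le y_i$. Let $h\ge1$ and fix an action $a$. By induction on $h$, the variable $Y_i(s')$ in Step 4 has mean at most
\[
M=1+\{Q(s,a)-Q_i(s,a)+4h\zeta\}/b_i,
\]
and $M\ge1$. This variable is independent of $x=\tilde g_i(s,a)/b_i$. On the event $x\le1/2$,
\[
\E(Z_{a,i}\mid x)\le(1-x)M\le M-x\le1+\{V(s)-V_i(s)+|\tilde g_i-g_i|+4h\zeta\}/b_i,
\]
where we used $Q\le V$ and $Q_i=V_i-g_i$. On the event $x>1/2$, the final bound holds because $Z_{a,i}=1$. By \eqref{gerr}, $\E Z_{a,i}$ is at most the right side of \eqref{sound}. The weights in \eqref{Y} are independent of $(Z_{a,i})_a$, so \eqref{sound} follows.

At height $(m+1)j$, formulas \eqref{X} and \eqref{sound} and the inequality $\ell\ge1$ give
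\[
\E X_{m+1,i}\le V_i+2\zeta+(V-V_i)+2(j+1)\zeta-6j\zeta\le V.
\]
Moreover, $|X_{m+1,i}|\le1+6j\zeta+\Lambda b_i\le R$. Both conclusions also hold for $i=0$, where the term in $Y_i$ is absent.

\medskip
\noindent\emph{Proof of (b).} Fix $s$ of height $(m+1)j$. Follow an optimal policy of the original problem for $j$ steps, ending at $u$, and write $\E^*$ for expectation along this path. Let $P_i\ge0$ be the expected sum of the gaps $g_i$ along the path. We have $V(s)=\E^*V(u)$, and Lemma \ref{tel} gives $V_i(s)=\E^*L_i(u)+P_i$. Thus
\begin{equation}\label{pd}
V(s)-V_i(s)=\E^*y_i(u)-P_i.
\end{equation}
Since $\E X_{m+1,0}\ge V_0-8j\zeta$, we obtain $y_{m+1,0}(s)\le\E^*y_0(u)+8j\zeta$, which proves (b).

\medskip
\noindent\emph{Proof of (c).} For a state $z$ in the segment, put $D(z)=\sum_{i=1}^I\E\log Y_i(z)$. This depends only on the marginal laws of the $Y_i(z)$. When $z$ is above height $mj$, we may therefore compute all of them from one array $(Z_{a,r})$. The product of the ratios \eqref{Y} then telescopes:
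\[
\prod_{i=1}^IY_i(z)=A^{-1}\sum_{a'}\prod_{r=1}^IZ_{a',r}\ge A^{-1}\prod_{r=1}^IZ_{a,r}
\qquad\text{for every }a.
\]
In Step 4 we always have $\log Z_{a,r}\ge\log Y_r(s')-2\ell x$. For $x\le1/2$, this follows from $\log(1-x)\ge-2x$. For $x>1/2$, it follows from $\log Y_r\le\ell$. Taking expectations and using \eqref{gerr}, we get, for every action $a$,
\begin{equation}\label{step}
D(z)\ge\E_{z,a}D(s')-2\ell\sum_{i=1}^I\frac{g_i(z,a)+4\zeta}{b_i}-\log A.
\end{equation}

By concavity, $\log(1+v)\ge\ell v/\Lambda$ for $0\le v\le\Lambda$. The logarithm is $1$-Lipschitz on $[1,\infty)$, so \eqref{leaf} gives
$D(u)\ge\sum_{i=1}^I\{\ell w_i(u)/\Lambda-2\zeta\}/b_i$ at height $mj$. Applying \eqref{step} along the optimal path from $s$ yields
\begin{equation}\label{D}
D(s)\ge\sum_{i=1}^I\frac{2\ell}{b_i}\Big\{\frac{\E^*w_i(u)}{2\Lambda}-P_i-5j\zeta\Big\}-j\log A.
\end{equation}

On the other hand, \eqref{X}, \eqref{pd} and $Y_i-1\ge\log Y_i$ give, for $1\le i\le I$,
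\begin{equation}\label{ynew}
y_{m+1,i}(s)\le V(s)-\E X_{m+1,i}(s)\le\E^*y_i(u)-P_i-\frac{b_i}{2\ell}\E\log Y_i(s)+8j\zeta.
\end{equation}
For $i>I$, we have $y_{m+1,i}(s)=V(s)=\E^*y_i(u)$. Define
\[
T(u)=\sum_{i\ge1}e^{-\theta i}y_i(u),\qquad T'(s)=\sum_{i\ge1}e^{-\theta i}y_{m+1,i}(s).
\]
Multiply \eqref{ynew} by $e^{-\theta i}$ and sum. The product $e^{-\theta i}b_i=\alpha_m/\Lambda$ does not depend on $i$, so the logarithmic terms add up to $-\alpha_mD(s)/(2\ell\Lambda)$. When \eqref{D} is inserted, the terms in $P_i$ cancel exactly, leaving
\begin{equation}\label{T}
T'(s)\le\E^*\Big\{T(u)-\frac1{2\Lambda}\sum_{i\ge1}e^{-\theta i}w_i(u)\Big\}
+\frac{\alpha_mj\log A}{2\ell\Lambda}+13Ij\zeta.
\end{equation}

By the definition of $w_i$, the inequality $\theta\Delta\le1$ and (b),
\[
\sum_{i\ge1}e^{-\theta i}w_i=(1-e^{-\theta\Delta})T-y_0\sum_{i=1}^{\Delta}e^{-\theta i}
\ge\frac{\theta\Delta}{2}T-8nj\zeta\Delta.
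\]
By \eqref{const} and \eqref{large}, $j\log A/\ell\le\mu j/(16\tau)\le\Delta/4$. Substitute these bounds into \eqref{T}, and use $\theta T\le\alpha_m$, $I\le n\Delta$ and $\Lambda\ge1$. This gives
\[
\theta T'(s)\le\alpha_m\Big(1-\frac{\theta\Delta}{4\Lambda}+\frac{\theta\Delta}{8\Lambda}\Big)+17\theta\Delta nj\zeta
\le\alpha_m\Big(1-\frac{\theta\Delta}{16\Lambda}\Big)\le\alpha_{m+1},
\]
where the second inequality uses \eqref{large}. This proves (c).

\medskip
\noindent\emph{Proof of (d).} Since $\tau\Delta\le\mu j/2\le\lambda j$, we have $G_me^{-\tau i}\ge1$ for $i\le m\Delta$, and $G_me^{\tau\Delta-\tau i}\ge1$ for $i\le I$. A run of $\hat L_i$ costs at most $FG_me^{-\tau i}$ calls. At height $mj+h$, a run of $\tilde V_i$ or $\tilde Q_i$ therefore costs at most $2\Gamma_0Fe^{\lambda h}G_me^{-\tau i}$.

Put $\beta=A/(1-e^{-\tau})=e^{\lambda-\mu/2}$. Summing over the actions and the grades $r\ge i$ in Step 4 shows that $Y_i$ at height $mj+h$ costs at most $c_hG_me^{-\tau i}$, where
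\[
c_0=2Fe^{\tau\Delta},\qquad c_h=\beta\,(c_{h-1}+e^{\tau\Delta}+4\Gamma_0Fe^{\lambda h}).
\]
The three terms pay for $Y_r(s')$, the draw of $s'$ and $\tilde g_r$. Since $1\le\beta\le e^\lambda$ and $\beta^je^{\tau\Delta}\le e^{\lambda j}$,
\[
c_j\le(2F+j+4j\Gamma_0Fe^\lambda)\,e^{\lambda j}.
\]
Adding the cost of $\tilde V_i$ gives at most $\Gamma e^{\lambda j}G_me^{-\tau i}$ calls for $X_{m+1,i}$. This proves (d) and completes the induction.

\medskip
\noindent\emph{The final estimator.} By \eqref{sup} with $m=n$,
\[
0\le V(s_*)-L_{n,i_*}(s_*)\le\alpha_ne^{\theta i_*}\le(\eps^2/4)(2/\eps)=\eps/2.
\]
The final estimator thus has RMS error at most $\eps/2+\zeta\le\eps$. It uses at most $FG_ne^{-\tau i_*}$ calls. We have $nj=H+o(H)$, $n\log\Gamma=o(H)$ and $\tau i_*=\mu H/(64\Lambda)+o(H)$. Hence
\[
\log N(H,H^{-\nu})\le\{\lambda-\mu/(64\Lambda)\}H+o(H).
\]
The constants $\mu$ and $\Lambda$ do not depend on $\nu$, so the theorem follows.
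\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
The lower bound is Proposition \ref{low}. For fixed $A$, let
\[
\lambda_*=\sup_{\nu>0}\,\limsup_{H\to\infty}H^{-1}\log N(H,H^{-\nu}).
\]
This is finite by Proposition \ref{base}, and it is the smallest attainable number. If $\lambda_*>\log A$, Theorem \ref{self} would give a smaller one. Hence $\lambda_*\le\log A$.

Apply Theorem \ref{lift} with $N_0=N(j,j^{-5})$, which is allowed for $j\ge10^5$. Then $\log W\le\{\log A+o(1)\}j$ as $j\to\infty$, so we can fix $j$ with $W^{(1+2/j)/j}\le A^{1+\delta}$. For $\eps\le1/3$,
\[
N(H,\eps)\le W^4A^{(1+\delta)H}\eps^{-\log_2W}\le A^{(1+\delta)H}\eps^{-5\log_2W}.
\]

It remains to make $p$ independent of $A$. For all but finitely many $A$, we have $4\times10^6q^2\le A^\delta$, and Proposition \ref{base} gives the bound with $p=7$. Let $p(\delta)$ be the maximum of $7$ and the finitely many remaining exponents.
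\end{proof}

\subsection{Proof of Corollary \ref{disc}}

\begin{proof}
Truncating at $H=\lceil\log[2/\{\eps(1-\gamma)\}]/\log(1/\gamma)\rceil$ steps changes the value by at most $\eps/2$. The discounted total multiplied by $1-\gamma$ is a payoff in $[0,1]$. Hence $N_\gamma(\eps)\le N(H,\eps(1-\gamma)/2)$, and Theorem \ref{main} gives the upper bound.

For the lower bound, let $H$ be the largest integer with $\gamma^{H-1}\ge3\eps$. Use the models of Proposition \ref{low}, paying $f$ at the $H$-th transition and nothing otherwise. Their values are multiplied by $\gamma^{H-1}$, so the same argument gives $N_\gamma(\eps)\ge A^H/2$.
\end{proof}

\subsection{Proof of Corollary \ref{ip}}

\begin{proof}
Take the states to be partial transcripts and the actions to be single prover bits. A transition appends the prover's bit and all verifier coins up to the next prover bit. One extra step supplies the initial coins, and completed transcripts remain unchanged. The payoff is the verifier's decision. Then $A=2$, $H=c(n)+1$, each call takes polynomial time, and $V(s_*)$ is the best acceptance probability. By Chebyshev's inequality, comparing an estimate of RMS error $1/20$ with $1/2$ decides membership with error probability at most $0.09$.

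We must check that the estimator runs on a randomized Turing machine. Fix a large $j$, put $\eps_0=10^{-5}j^{-4}$, and take an algorithm for horizon $j$ with error $\eps_0/4$, output in $[0,1]$ and $N_0=N(j,\eps_0/4)$ calls. Round the payoffs it sees and its output to a finite rational grid of mesh at most $\eps_0/4$. Its error is then at most $3\eps_0/4$. By Condition \ref{C2}, it is now a mixture of finitely many finite decision trees. Replacing the mixing weights by sufficiently close dyadic rationals keeps the error below $\eps_0$. The result is a fixed finite program.

Use this program in the proof of Theorem \ref{lift}. Each $\hat V_i$ at positive height is an average of $144j^2$ values of $\hat V_{i-1}$, plus $\sigma_h2^{-i}$ times a rational from a fixed finite set. All numbers are therefore rationals with $O(H)$ bits. That proof counts invocations as well as calls, so the running time is at most a polynomial times its cost bound. Since $\lambda_*\le\log2$, a sufficiently large $j$ makes this bound $O(2^{(1+\delta)H})$.
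\end{proof}

\end{document}
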